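\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Gronwall's conjecture for 3-webs\\ with or without infinitesimal symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agafonov proved that a non-flat planar 3-web with an infinitesimal symmetry has at most one
linearization up to projective transformations. We give a short proof, free of normal forms and
case analysis, based on Vieta's formula and the uniformization theorem. The symmetry is never
used, so the argument proves the Gronwall conjecture for all non-flat 3-webs.
\end{abstract}

\section{Introduction}

Three pairwise transverse foliations of a plane domain make up a 3-web. One calls the web linear
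when every leaf is a piece of a straight line. A linearization of a web is a local diffeomorphism
into the projective plane that makes the web linear. Two linearizations
$\varphi,\widetilde\varphi$ are projectively equivalent when $\widetilde\varphi=T\circ\varphi$
for some $T\in PGL(3,\mathbb C)$. A web is flat when it is locally diffeomorphic to three
families of parallel lines.

A flat web has many inequivalent linearizations: by the theorem of Graf and Sauer \cite{GS}, the
lines dual to the points of any reduced cubic form a flat web. Gronwall \cite{Gr} conjectured in
1912 that flat webs are the only ones with inequivalent linearizations.

Bol \cite{Bo} showed that a non-flat 3-web has finitely many classes of linearizations, and the
bound 15 was obtained in \cite{GMS,GL}. The conjecture has been confirmed for webs whose
curvature vanishes to order three at a point (Wang \cite{Wa}), for webs with an infinitesimal
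symmetry (Agafonov \cite{A1}), and for webs containing two pencils of lines (Agafonov \cite{A2}).
A solution of the general problem is claimed by Shelekhov \cite{Sh}, although the later papers
\cite{D1,D2} still treat the conjecture as open. We have not examined the argument of \cite{Sh}
and make no use of it.

Our starting point is the theorem of \cite{A1}. Its proof there has three stages. Bol's
finiteness theorem shows that the symmetry is projective. The symmetric linear webs are then
sorted into 26 families of normal forms. Finally, for each of ten pairs of symmetry types, the
monodromy of explicit web equations yields a fourth family of lines, and uniqueness for 4-webs
applies.

We replace all three stages by the following observations about a non-projective map between two
linear 3-webs.
\begin{itemize}
\item Record each web line together with its image, so that each foliation becomes a germ of a
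curve. By Vieta's formula, each of the three curves is a rational expression in the other two
and their derivatives.
\item Consequently, the correspondence between two foliations along a leaf of the third extends
to an isomorphism between the full Riemann surfaces of their curves.
\item Three such correspondences compose to an automorphism of a Riemann surface, which is a
M\"obius map in a uniformizing coordinate. This forces the curvature of the web to vanish.
\end{itemize}
No symmetry enters, and we obtain the conjecture for every non-flat 3-web (Theorem \ref{main}).
The proof relies on three textbook results, stated where they are used: the local fundamental
theorem of projective geometry, the local parametrization of analytic curves, and the
uniformization theorem.

Several ingredients have earlier sources. The idea of continuing the families of lines
analytically is taken from \cite{A1}, where the continuation comes from explicit formulas. The
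cubic equation for the web directions is classical; see H\'enaut \cite{He} and
\cite[Section 2]{A1}. The use of an addition formula to continue a function, and the Riemann
surface of a germ, go back to Weierstrass. The link between curvature and the composition of the
three correspondences is the hexagon construction of Thomsen and Blaschke \cite{BB}.

As in \cite{A1}, we work over $\mathbb C$. Webs and maps are holomorphic and their domains are
connected. Real smooth webs are treated at the end, in Corollary \ref{smooth}.

\section{An addition formula for non-projective morphisms}\label{addition}

\begin{definition}
A local diffeomorphism $\psi$ is a morphism of a linear 3-web if it sends every leaf into a
straight line.
\end{definition}

Write a morphism in affine coordinates as $\psi(x,y)=(\tilde x,\tilde y)$, and let
$[\cdot\,,\cdot]$ denote the determinant of two vectors. At each point consider the binary cubic
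form
$$
Q(\xi)=[\,d\psi(\xi),\,d^2\psi(\xi,\xi)\,].
$$
For $\xi=(1,p)$ it reads
\begin{equation}\label{cubic}
Q(1,p)=[\psi_x+p\psi_y,\ \psi_{xx}+2p\psi_{xy}+p^2\psi_{yy}]=Q_0+Q_1p+Q_2p^2+Q_3p^3.
\end{equation}
A regular curve is straight exactly when its acceleration is parallel to its velocity. Hence a
piece of a line with direction $\xi$ has a straight image if and only if $Q(\xi)=0$ along it. In
particular, $Q$ vanishes on the three web directions.

If $Q\equiv0$, then $\psi$ is projective. This is the local fundamental theorem of projective
geometry: a local diffeomorphism of a plane domain, holomorphic or real smooth, that sends all
pieces of lines into lines is projective (see, e.g., \cite{Sf}).

\smallskip

In this section and the next one, we fix {\it a point $o$ at which the form $Q$ is not zero}.
Choose the affine coordinates so that $o=(0,0)$ and neither the three leaves through $o$ nor
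their images are vertical. A nonzero binary cubic vanishes on at most three directions, so
$Q_3=Q(0,1)\ne0$ at $o$.

For a point near $o$, write the leaf of the $i$th foliation through it, and the image of this
leaf, as
$$
y=p_ix+q_i,\qquad \tilde y=\tilde p_i\tilde x+\tilde q_i,\qquad i=1,2,3.
$$
The slopes $p_1,p_2,p_3$ are the three distinct roots of (\ref{cubic}). Therefore
\begin{equation}\label{vieta}
p_1+p_2+p_3=-Q_2/Q_3.
\end{equation}
The function $q_i$ is a first integral of the $i$th foliation. Since $q_i(0,y)=y$, we have
$q_i=0$ and $dq_i\ne0$ at $o$. Thus $p_i,\tilde p_i,\tilde q_i$ are holomorphic functions of
$q_i$, and we get three injective germs of curves
$$
\Gamma_i:(\mathbb C,0)\to\mathbb C^4\subset(\mathbb P^1)^4,\qquad
\Gamma_i(q_i)=(p_i,q_i,\tilde p_i,\tilde q_i).
$$

Let $\{i,j,k\}=\{1,2,3\}$. By transversality, each of $q_i,q_j$ is a local coordinate on the leaf
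$q_k=0$. Define the germ of a biholomorphism $h_{ij}:(\mathbb C,0)\to(\mathbb C,0)$ by
\begin{equation}\label{transfer}
q_j=h_{ij}(q_i)\quad\mbox{on the leaf } q_k=0.
\end{equation}
Clearly $h_{ji}=h_{ij}^{-1}$.

\begin{lemma}\label{rational}
Each component of $\Gamma_j\circ h_{ij}$ is a quotient of two polynomials in the components of
$\Gamma_i$ and their derivatives, with denominator not vanishing at $q_i=0$.
\end{lemma}
{\it Proof:} Use $q_i,q_k$ as local coordinates at $o$. Let $\mathcal R$ be the ring of germs
$F/G$, where $F$ and $G$ are polynomials in the components of $\Gamma_i(q_i)$, $\Gamma_k(q_k)$
and their derivatives, and $G(o)\ne0$. It is closed under $\partial_{q_i}$, under
$\partial_{q_k}$, and under division by its elements not vanishing at $o$.

Intersecting two lines, we get
$$
x=\frac{q_k-q_i}{p_i-p_k},\qquad y=p_ix+q_i,\qquad
\tilde x=\frac{\tilde q_k-\tilde q_i}{\tilde p_i-\tilde p_k},\qquad
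\tilde y=\tilde p_i\tilde x+\tilde q_i,
$$
so $x,y,\tilde x,\tilde y\in\mathcal R$. The Jacobi matrix $\partial(x,y)/\partial(q_i,q_k)$ has
entries in $\mathcal R$ and is invertible at $o$. Hence $\mathcal R$ is also closed under
$\partial_x$ and $\partial_y$, and so it contains $Q_2$ and $Q_3$. Now (\ref{vieta}) gives
$p_j\in\mathcal R$. Then $\mathcal R$ also contains
$$
q_j=y-p_jx,\qquad
\tilde p_j=\frac{\tilde y_x+p_j\tilde y_y}{\tilde x_x+p_j\tilde x_y},\qquad
\tilde q_j=\tilde y-\tilde p_j\tilde x,
$$
the denominator being nonzero at $o$ because the image leaf is not vertical. It remains to put
$q_k=0$, which turns $\Gamma_k$ and its derivatives into constants.
\hfill $\Box$

\section{Riemann surfaces of the three foliations}\label{surfaces}

We need the full analytic continuation of a germ, with its poles and algebraic branch points
included. This is the {\it analytisches Gebilde} of Weierstrass (see \cite{We}). We recall its
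construction in order to exhibit the property that we use.

\begin{lemma}\label{maximal}
Let $\Gamma:(\mathbb C,0)\to M$ be an injective holomorphic germ with values in a complex
manifold. There is a connected Riemann surface $X$, containing a neighborhood of
$0\in\mathbb C$, with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma$ extends to a holomorphic map $X\to M$.
\item[(b)] Let $Z$ be a connected Riemann surface and $h:(Z,z_0)\to(\mathbb C,0)$ a non-constant
holomorphic germ. If $\Gamma\circ h$ extends to a holomorphic map $Z\to M$, then $h$ extends to a
holomorphic map $Z\to X$.
\end{enumerate}
\end{lemma}
{\it Proof:} By a branch we mean a germ of an irreducible analytic curve at some point of $M$,
called its center. The following local facts are standard (see \cite[Chapter 1]{Ch}).
\begin{enumerate}
\item[(i)] Every branch has an injective holomorphic parametrization $\nu:(\mathbb C,0)\to M$.
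\item[(ii)] Every non-constant holomorphic germ $G:(\mathbb C,0)\to M$ traces a branch, and
$\nu^{-1}\circ G$ is holomorphic for any such parametrization $\nu$ of this branch.
\item[(iii)] Two different branches with the same center meet, locally, only at the center.
\end{enumerate}
Let $\mathcal X$ be the set of all branches. For a non-constant holomorphic map $G:Z\to M$ of a
connected Riemann surface, let $\widehat G:Z\to\mathcal X$ send $z$ to the branch traced by $G$
near $z$. As charts on $\mathcal X$ take the maps $\widehat\nu$, where $\nu$ is an injective
holomorphic map of a disc into $M$. They cover $\mathcal X$ by (i), they are holomorphically
compatible by (ii), and the resulting topology is Hausdorff by (iii). Every map $\widehat G$ is
holomorphic, again by (ii).

Let $X$ be the connected component of $\mathcal X$ containing $\widehat\Gamma(0)$, and identify a
small disc around $0\in\mathbb C$ with its image under the chart $\widehat\Gamma$. The map
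sending a branch to its center extends $\Gamma$, which proves (a). If $G:Z\to M$ extends
$\Gamma\circ h$, then $\widehat G=\widehat\Gamma\circ h$ near $z_0$, and $\widehat G(Z)\subset X$
because $Z$ is connected. This proves (b).
\hfill $\Box$

\medskip

Let $X_i$ be the Riemann surface given by Lemma \ref{maximal} for $\Gamma_i$, with
$M=(\mathbb P^1)^4$.

\begin{proposition}\label{iso}
Each germ $h_{ij}$ extends to a biholomorphism $X_i\to X_j$.
\end{proposition}
{\it Proof:} By (a), the components of $\Gamma_i$ are meromorphic functions on $X_i$. One of them
is the non-constant function $q_i$, so all their derivatives with respect to $q_i$ are
meromorphic on $X_i$ too. By Lemma \ref{rational}, the germ $\Gamma_j\circ h_{ij}$ therefore
extends to a holomorphic map $X_i\to(\mathbb P^1)^4$. By (b), the germ $h_{ij}$ extends to a
holomorphic map $X_i\to X_j$.

In the same way $h_{ji}$ extends to a holomorphic map $X_j\to X_i$. Both compositions of these
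two maps equal the identity near $0$, hence everywhere.
\hfill $\Box$

\section{Gronwall's conjecture}

Let $u,v,w$ be first integrals of the three foliations of a web, with non-vanishing
differentials, and write $w=f(u,v)$. The Blaschke curvature of the web is the 2-form
$$
\kappa=\partial_u\partial_v\ln(f_u/f_v)\;du\wedge dv.
$$
It does not depend on the choice of the first integrals, since another choice multiplies
$f_u/f_v$ by a function of $u$ and by a function of $v$. If $\kappa\equiv0$, then locally
$f_u/f_v=A'(u)/B'(v)$ for some functions $A,B$. In that case $A(u)$, $B(v)$ and $A(u)+B(v)$ are
first integrals of the three foliations, and the web is flat.

\begin{theorem}\label{main}
Every morphism of a non-flat linear 3-web is projective. Consequently, any two linearizations of
a non-flat 3-web are projectively equivalent. In particular, this holds for non-flat 3-webs with
an infinitesimal symmetry.
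\end{theorem}
{\it Proof:} Suppose that a linear 3-web has a non-projective morphism. Then $Q\ne0$ on a
non-empty open set. We show that $\kappa$ vanishes at every point $o$ of this set. By the
identity theorem it then vanishes everywhere, and the web is flat.

Apply Sections \ref{addition} and \ref{surfaces} at $o$. By Proposition \ref{iso}, the
composition $h_{31}\circ h_{23}\circ h_{12}$ is an automorphism of $X_1$ fixing $0$. By the
uniformization theorem (see \cite[\S27]{Fo}), there is a universal covering $\pi:U\to X_1$ with
$\pi(0)=0$, where $U$ is $\mathbb P^1$, $\mathbb C$ or the unit disc. Our automorphism lifts to
an automorphism $g$ of $U$ fixing $0$. In all three cases {\it $g$ is a M\"obius transformation}.

Let $\sigma$ be the local inverse of $\pi$ with $\sigma(0)=0$, and take the first integrals
$$
u=\sigma(q_1),\qquad v=\sigma\circ h_{31}\circ h_{23}(q_2),\qquad w=\sigma\circ h_{31}(q_3).
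$$
By (\ref{transfer}), we have $w=u$ on the leaf $v=0$, $w=v$ on the leaf $u=0$, and $v=g(u)$ on
the leaf $w=0$. The first two relations give
$$
w=f(u,v)=u+v+uv\,(c+au+bv+\dots)
$$
with some constants $a,b,c$. Hence $\kappa=2(a-b)\,du\wedge dv$ at $o$. The third relation,
$f(u,g(u))=0$, gives
$$
g(u)=-u+cu^2+(a-b-c^2)u^3+\dots
$$
The only M\"obius transformation whose expansion begins with $-u+cu^2$ is
$$
\frac{-u}{1+cu}=-u+cu^2-c^2u^3+\dots
$$
Thus $a=b$, and $\kappa$ vanishes at $o$. This proves the first claim.

Now let $\varphi,\widetilde\varphi$ be two linearizations of a non-flat web. Since $\kappa$ is
holomorphic, the web remains non-flat on every open subset. On a small open set,
$\widetilde\varphi\circ\varphi^{-1}$ is therefore a morphism of a non-flat linear web, and so it
equals some $T\in PGL(3,\mathbb C)$. By the identity theorem,
$\widetilde\varphi=T\circ\varphi$ everywhere.
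\hfill $\Box$

\medskip

\noindent{\bf Remark 1.} By Theorem \ref{main}, non-flat linear 3-webs that are not projectively
equivalent are not diffeomorphic, and every diffeomorphism preserving such a web is projective.
For the normal forms of non-flat symmetric webs, these are the two assertions of
\cite[Theorem 4]{A1}. Applying the theorem to a local flow, one also sees that every
infinitesimal symmetry of a non-flat linear 3-web is projective.

\medskip

\noindent{\bf Remark 2.} The map $g$ goes halfway around Thomsen's hexagon centered at $o$. A
M\"obius transformation with multiplier $-1$ at a fixed point is an involution, so the last step
of the proof says that the hexagons close.

\medskip

The real smooth case follows formally from the holomorphic one. (Compare \cite{A2}, where
analyticity of webs with inequivalent linearizations is obtained by a compatibility analysis.)

\begin{corollary}\label{smooth}
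A $C^\infty$ morphism of a $C^\infty$ linear 3-web in the real plane is projective near every
point where $\kappa\ne0$.
\end{corollary}
{\it Proof:} It suffices to exclude a point $o$ at which both $\kappa$ and $Q$ are nonzero. Given
such a point, choose coordinates as in Section \ref{addition}. The slopes
$p_i=-\partial_xq_i/\partial_yq_i$, the coefficients of $Q$ and the function
$K=\kappa/(dx\wedge dy)$ are rational expressions over $\mathbb Q$ in the derivatives of
$q_1,q_2,q_3,\tilde x,\tilde y$. Their denominators are products of the factors $\partial_yq_i$
and $p_i-p_j$. Linearity of the web and of its image means
$$
\partial_xp_i+p_i\partial_yp_i=0,\qquad Q(1,p_i)=0,\qquad i=1,2,3,
$$
while $\partial_yq_i$, $p_i-p_j$, $[\psi_x,\psi_y]$, $Q_3$ and $K$ are nonzero at $o$. The Taylor
series of the five functions at $o$ satisfy the same equations and inequations in the field of
fractions of $\mathbb R[[x,y]]$.

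Seidenberg's embedding theorem (see \cite[Theorem 1]{PPR}) states that a field with two commuting
derivations, finitely generated over $\mathbb Q$ as a differential field, embeds into the
differential field of meromorphic functions on some domain in $\mathbb C^2$. Apply it to the
differential field generated by the five series. On a small ball we obtain a holomorphic non-flat
linear 3-web with a non-projective morphism, contrary to Theorem \ref{main}.
\hfill $\Box$

\end{document}
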